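\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.85cm]{geometry}
\usepackage{mathtools,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathscr A}
\newcommand{\sP}{\mathscr P}
\newcommand{\cK}{\mathcal K}
\newcommand{\Hopf}{\mathsf H}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title[Morse index and multiplicity of critical links]
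{Morse Index and Multiplicity of Critical Links for the M\"obius Cross Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A31, 58E05; Secondary 57K10, 53C22}
\keywords{M\"obius cross energy, Hopf link, Morse index, min-max}

\begin{document}

\begin{abstract}
We study critical points of the M\"obius cross energy of two-component links in $\Sph^3$, with no bound on their energy. We prove that a critical link has Morse index one in $\Sph^4$ if and only if it is the standard Hopf link, up to M\"obius transformations. It follows that every critical link, split or not, has energy at least $2\pi^2$. In contrast, for every integer $k$ we construct critical links with linking number $k$, arbitrarily large energy, and Morse index at most one in $\Sph^3$.
\end{abstract}

\maketitle

\section{Introduction and main theorems}\label{sec:intro}

Let $\Sph^1=\R/2\pi\Z$, and let $g_0$ be the round metric of $\Sph^n\subset\R^{n+1}$. A pair $\Gamma=(\gamma_1,\gamma_2)$ of closed rectifiable curves in $\Sph^n$ with disjoint images has M\"obius cross energy
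\[
 E(\Gamma)=\int_{\gamma_1}\int_{\gamma_2}\frac{\dd\ell_1(x)\dd\ell_2(y)}{|x-y|^2},
\]
where length is counted with multiplicity. This M\"obius invariant companion of O'Hara's knot energy \cite{OH} was studied by Freedman, He, and Wang \cite{FHW}. In $\Sph^3$, the Gauss integral gives
\begin{equation}\label{eq:Gauss}
 E(\Gamma)\ge4\pi|\lk(\Gamma)|.
\end{equation}
The standard Hopf link $\Hopf$ consists of the unit circles in two orthogonal planes of $\R^4$, and $E(\Hopf)=2\pi^2$. It was conjectured in \cite{FHW} to be the non-split link of least energy. He \cite{He} proved that a minimizer exists, and the conjecture was settled in \cite{AMN}.

\begin{theorem}[Agol--Marques--Neves]\label{thm:AMN}
A non-split two-component link in $\Sph^3$ has $E\ge2\pi^2$, with equality only for M\"obius images of $\Hopf$.
\end{theorem}

Recently Li and Li \cite{LL} passed from minimizers to critical points. We use their setting and add the Morse index to it.

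\begin{definition}
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item $\sA$ is the space of pairs of regular closed $H^2$ curves in $\Sph^3$ with disjoint images. A component may cross itself or be multiply covered. A pair is \emph{critical} if the first variation of $E$ vanishes.
\item ${\rm G}\cdot\Hopf$ is the set of pairs obtained from $\Hopf$ by a M\"obius transformation and by reparametrizing the two components.
\item Regard $\Sph^3$ as an equator of $\Sph^n$, $n\ge3$. By reflection symmetry, a critical pair $\Gamma\in\sA$ is also critical in $\Sph^n$. Its \emph{Morse index} $\ind_n(\Gamma)$ is the largest dimension of a space of variation fields tangent to $\Sph^n$ on which $\delta^2E_\Gamma$ is negative definite.
\end{enumerate}
\end{definition}

\begin{theorem}[Li--Li]\label{thm:LL}
For some $\eps_0>0$, all non-split critical pairs with $E\le2\pi^2+\eps_0$ lie in ${\rm G}\cdot\Hopf$.
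\end{theorem}

This raises the question of what distinguishes the Hopf link among \emph{all} critical pairs. For minimal surfaces there is a classical answer. By Urbano's theorem \cite{Ur}, the Clifford torus has the least Morse index among closed orientable minimal surfaces in $\Sph^3$ other than great spheres, and is characterized by this property. That theorem is a key step in \cite{MN}, and hence in \cite{AMN}. Our first result is its analogue for links. It assumes nothing about the energy or the link type.

\begin{theorem}\label{thm:index}
Let $\Gamma\in\sA$ be critical and let $n\ge4$. If $\Gamma\in{\rm G}\cdot\Hopf$, then $\ind_n(\Gamma)=n-3$. Otherwise $\ind_n(\Gamma)\ge2(n-3)$. In particular,
\[
 \ind_4(\Gamma)=1\quad\Longleftrightarrow\quad\Gamma\in{\rm G}\cdot\Hopf .
\]
\end{theorem}

\begin{corollary}\label{cor:energy}
Every critical pair $\Gamma\in\sA$, split or not, has $E(\Gamma)\ge2\pi^2$. Equality holds exactly on ${\rm G}\cdot\Hopf$.
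\end{corollary}

The proof does not use Theorem~\ref{thm:AMN}. Applied to He's minimizer, the corollary therefore recovers that theorem without minimal surfaces. It also removes the non-split hypothesis from Theorem~\ref{thm:LL}; see Remark~\ref{rem:split}.

Our second result shows that the extra dimension is needed. The Hopf link is not characterized by its linking number, even among pairs of index at most one in $\Sph^3$.

\begin{theorem}\label{thm:many}
There is a constant $C$ such that, for all integers $k$ and $j>|k|$, there is a smooth critical pair $\Gamma\in\sA$ with
\[
 \lk(\Gamma)=k,\qquad \ind_3(\Gamma)\le1,\qquad 4\pi(2j-k)\le E(\Gamma)\le Cj .
\]
Thus each linking number, including $0$ and $\pm1$, is carried by infinitely many M\"obius inequivalent critical pairs of index at most one.
\end{theorem}

A multiple cover of $\Hopf$ with linking number $k$ has energy $2\pi^2|k|$, so for large $j$ these pairs are not such covers.

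\begin{remark}
The use of balanced coordinate functions as test functions goes back to Hersch \cite{Her} and Li--Yau \cite{LY}. The invariant $\sigma_j$ of Section~\ref{sec:loops} is a version, for loops of classical links, of the self-intersection invariants of Fenn--Rolfsen \cite{FR} and Kirk \cite{Kirk}; see also \cite{KL,Mel}. The deformation of Section~\ref{sec:compact} is Birkhoff's \cite{Bir}, applied to the two components in turn, and the index estimate follows the usual pattern for min-max critical points \cite{LS}. Critical configurations can also be produced by symmetry, as Kim and Kusner did for knots \cite{KK}, but that method does not bound the index.
\end{remark}

\begin{remark}
We do not determine the optimal $\eps_0$ in Theorem~\ref{thm:LL}, or the least energy for a given linking number $|k|\ge2$. Nor do we identify the isotopy types of the pairs in Theorem~\ref{thm:many}, whose components may have self-intersections.
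\end{remark}

\noindent{\bf Outline of the paper.}
Section~\ref{sec:var} computes the second variation transverse to $\Sph^3$. Section~\ref{sec:one} proves Theorem~\ref{thm:index} and Corollary~\ref{cor:energy}. Section~\ref{sec:loops} constructs loops of links with large min-max value. Section~\ref{sec:compact} gives a shortening process and its compactness property, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:many}.

\section{First and second variation}\label{sec:var}

In this section we write the Euler--Lagrange equation in ambient form and compute the Hessian in the directions normal to $\Sph^3$.

For a closed curve $\gamma$ in $\Sph^3$ put
\[
 \rho_\gamma(z)=\int_\gamma\frac{\dd\ell(x)}{|z-x|^2}\quad(z\in\R^4\setminus\gamma),
 \qquad g_\gamma=\rho_\gamma^2\,g_0\quad\text{on }\Sph^3\setminus\gamma,
\]
and write $\rho_i=\rho_{\gamma_i}$. A M\"obius transformation $\phi$ is an isometry from $g_\gamma$ to $g_{\phi\gamma}$. The energy is the $g_{\gamma_2}$-length of $\gamma_1$, and also the $g_{\gamma_1}$-length of $\gamma_2$. A pair is critical exactly when each component is a closed geodesic for the metric of the other, and it is then smooth in arclength \cite[Propositions 2.2 and 3.4]{LL}.

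Let $\Gamma$ be critical. In Sections~\ref{sec:var} and~\ref{sec:one}, $x$ runs over $\gamma_1$, $y$ runs over $\gamma_2$, and a prime is an arclength derivative. On the parameter torus set
\[
 c=x\cdot y,\qquad
 \dd\mu=\frac{2\dd\ell_1\dd\ell_2}{|x-y|^4}=\frac{\dd\ell_1\dd\ell_2}{2(1-c)^2},
 \qquad\text{so that}\quad E=\int(1-c)\dd\mu .
\]

\begin{lemma}
With $D$ the Euclidean gradient in $\R^4$,
\begin{equation}\label{eq:EL}
 (\rho_1y')'=D\rho_1(y)=2\int_{\gamma_1}\frac{x-y}{|x-y|^4}\dd\ell_1(x).
\end{equation}
\end{lemma}

\begin{proof}
The component tangent to $\Sph^3$ is the geodesic equation of $g_{\gamma_1}$. The inner product of either side with $y$ is $-\rho_1$, since $(x-y)\cdot y=-|x-y|^2/2$.
\end{proof}

\begin{proposition}\label{prop:Q}
For functions $f$ on $\gamma_1$ and $g$ on $\gamma_2$, let
\begin{equation}\label{eq:Q}
 Q(f,g)=\int\Bigl[(1-c)\bigl(f'^2+g'^2\bigr)-(f-g)^2\Bigr]\dd\mu .
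\end{equation}
Then $\ind_n(\Gamma)=\ind_3(\Gamma)+(n-3)\ind Q$.
\end{proposition}

\begin{proof}
Consider $x_\tau=\cos(\tau f)\,x+\sin(\tau f)\,e_5$ and $y_\tau=\cos(\tau g)\,y+\sin(\tau g)\,e_5$. Up to $O(\tau^3)$,
\[
 |x_\tau'|=1+\tfrac{\tau^2}2(f'^2-f^2),\qquad
 1-x_\tau\cdot y_\tau=1-c+\tfrac{\tau^2}2\bigl(c(f^2+g^2)-2fg\bigr),
\]
and similarly for $|y_\tau'|$. Substitution in $E$ gives $\delta^2E=Q(f,g)$. The reflections $e_a\mapsto-e_a$, $a\ge5$, fix $\Gamma$ and preserve $E$, so all mixed terms vanish. The Hessian in $\Sph^n$ is therefore the direct sum of the Hessian in $\Sph^3$ and $n-3$ copies of $Q$.
\end{proof}

Put $Q_1(f)=Q(f,0)$ and $Q_2(g)=Q(0,g)$, defined on $H^1$, and denote the associated bilinear forms by $Q_i[\cdot,\cdot]$. A M\"obius transformation of $\Sph^3$ extends to $\Sph^4$ and multiplies $e_5$ by a positive function along the equator. Hence the indices of $Q$, $Q_1$ and $Q_2$ are M\"obius invariant. Since $Q_i(1)<0$,
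\begin{equation}\label{eq:indices}
 1\le\ind Q_i\le\ind Q .
\end{equation}

\begin{lemma}\label{lem:affine}
For every affine function $A$ on $\R^4$ and every $H^1$ function $\varphi$ on $\gamma_2$,
\begin{equation}\label{eq:affine}
 Q_2[A(y),\varphi]=-\int A(x)\,\varphi\dd\mu .
\end{equation}
\end{lemma}

\begin{proof}
Multiplying \eqref{eq:EL} by $\varphi$ and integrating by parts gives
\[
 \int(1-c)\,A(y)'\varphi'\dd\mu=\int\bigl(A(y)-A(x)\bigr)\varphi\dd\mu .
\]
Now subtract $\int A(y)\varphi\dd\mu$ from both sides.
\end{proof}

\section{Critical pairs of index one}\label{sec:one}

We show that a component with $\ind Q_i=1$ is embedded, place it in a balanced position, and then deduce rigidity from a chain of inequalities whose ends coincide.

\begin{lemma}\label{lem:embedded}
If $\ind Q_2=1$, then $\gamma_2$ is embedded.
\end{lemma}

\begin{proof}
Suppose that $\gamma_2$ passes through a point $p$ at two different parameters. These divide $\Sph^1$ into two arcs. The function $A(z)=1-p\cdot z$ is positive on $\Sph^3\setminus\{p\}$. Let $\varphi_\pm$ be equal to $A(y)$ on one of the arcs and to zero on the other. These are nonzero, nonnegative $H^1$ functions, and $Q_2[\varphi_+,\varphi_-]=0$. By \eqref{eq:affine},
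\[
 Q_2(\varphi_\pm)=Q_2[A(y),\varphi_\pm]=-\int A(x)\varphi_\pm\dd\mu<0 .
\]
Thus $\ind Q_2\ge2$.
\end{proof}

Every orientation-preserving M\"obius transformation of $\Sph^3$ is a rotation composed with one of the maps
\[
 T_b(z)=(1-|b|^2)\frac{z-b}{|z-b|^2}-b,\qquad |b|<1,
\]
whose conformal factor is $(1-|b|^2)/|z-b|^2$. We write $L$ for round length.

\begin{lemma}\label{lem:balance}
A smooth embedded closed curve $\gamma$ has a M\"obius image with $\int_\gamma y\dd\ell=0$.
\end{lemma}

\begin{proof}
Let $\eps>0$. Since $\gamma$ is embedded, its length inside any ball of sufficiently small radius $t$ is at most $2(1+\eps)t$. For $b=r\xi$ with $|\xi|=1$ we have $|y-b|^2=(1-r)^2+r|y-\xi|^2$. Hence, uniformly in $\xi$ as $r\to1$,
\[
 L(T_b\gamma)\le(1+\eps)\int_\R\frac{(1-r^2)\dd t}{(1-r)^2+rt^2}+O(1-r)
 =(1+\eps)\,\pi\,\frac{1+r}{\sqrt r}+O(1-r).
\]
So $\limsup_{|b|\to1}L(T_b\gamma)\le2\pi$. On the other hand, some M\"obius image of $\gamma$ contains two antipodal points and has length at least $2\pi$. Therefore some M\"obius image has maximal length. For this image, the gradient of $L(T_b\gamma)$ at $b=0$ vanishes, and that gradient is $2\int y\dd\ell$.
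\end{proof}

\begin{proposition}\label{prop:rigid}
If $\ind Q_2=1$, then a M\"obius transformation carries the images of $\gamma_1$ and $\gamma_2$ onto the two circles of $\Hopf$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:embedded} and~\ref{lem:balance} we may assume that $\int_{\gamma_2}y\dd\ell_2=0$. Set
\[
 M=\int\dd\mu,\qquad S=\int c\dd\mu,\qquad \beta=\int y\dd\mu,\qquad\text{so that}\quad M=S+E .
\]
Choose a unit vector $e$ with $\beta=|\beta|e$, and put
\[
 P=\int(e\cdot x)(e\cdot y)\dd\mu,\qquad J=\int(e\cdot y)^2(2-c)\dd\mu .
\]
We bound $|\beta|^2$ from both sides.

\emph{The index hypothesis.} By \eqref{eq:affine}, the bilinear form
\[
 B(A,\tilde A)=\int A(x)\tilde A(y)\dd\mu=-Q_2[A(y),\tilde A(y)]
\]
on affine functions is symmetric, and it is not positive definite on any plane. Since $B(1,1)=M>0$, we get $M\,B(A,A)\le B(1,A)^2$. For $A(z)=a\cdot z$ this says
\[
 M\int(a\cdot x)(a\cdot y)\dd\mu\le(a\cdot\beta)^2 .
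\]
The integral is thus nonpositive when $a\perp e$. Its sum over an orthonormal basis is $S$. Therefore
\begin{equation}\label{eq:step1}
 S\le P,\qquad MP\le|\beta|^2 .
\end{equation}

\emph{The balancing condition.} The measure $(1-c)^2\dd\mu=\frac12\dd\ell_1\dd\ell_2$ is a product, so $y$ and $c$ have zero integral against it. As $1-(1-c)^2=c(2-c)$, it follows that
\[
 S=\int c^2(2-c)\dd\mu\ge0,\qquad |\beta|=\int(e\cdot y)\,c\,(2-c)\dd\mu .
\]
The Cauchy--Schwarz inequality for the positive measure $(2-c)\dd\mu$ gives
\begin{equation}\label{eq:step2}
 |\beta|^2\le SJ .
\end{equation}

\emph{The Euler--Lagrange equation.} Taking $A(z)=e\cdot z$ and $\varphi=e\cdot y$ in \eqref{eq:affine}, we find
\[
 \int(e\cdot y)^2\dd\mu=P+\int(1-c)(e\cdot y')^2\dd\mu .
\]
Since $y$ and $y'$ are orthonormal,
\begin{equation}\label{eq:step3}
 J=P+\int(1-c)\bigl[(e\cdot y)^2+(e\cdot y')^2\bigr]\dd\mu\le P+E .
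\end{equation}

Combining \eqref{eq:step1}--\eqref{eq:step3}, we obtain
\[
 (S+E)P\le|\beta|^2\le SJ\le S(P+E).
\]
Hence $P\le S$. By \eqref{eq:step1}, $P=S$, and equality holds throughout. If $S=0$, then $c\equiv0$. If $S>0$, then $J=P+E>0$, and equality in \eqref{eq:step2} forces $c\equiv\lambda\,e\cdot y$ for a constant $\lambda$. In both cases there is $v\in\R^4$ with
\[
 (x-v)\cdot y=0\qquad\text{for all }x\in\gamma_1,\ y\in\gamma_2 .
\]

Let $V$ be the linear span of $\gamma_2$. Then $\gamma_1\subset v+V^\perp$, and we may take $v\in V$. A line meets $\Sph^3$ in at most two points, so $\dim V=\dim V^\perp=2$ and $|v|<1$. The two regular curves thus cover the circles $V\cap\Sph^3$ and $(v+V^\perp)\cap\Sph^3$. Choose $b\in V$ with $|b|<1$ and $v=2b/(1+|b|^2)$. Then $T_b$ preserves the first circle and maps the second onto $V^\perp\cap\Sph^3$.
\end{proof}

Lemma~\ref{lem:embedded} applies equally to $\gamma_1$. Together with Proposition~\ref{prop:rigid}, it shows that
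\begin{equation}\label{eq:dichotomy}
 \Gamma\notin{\rm G}\cdot\Hopf\quad\Longrightarrow\quad\max(\ind Q_1,\ind Q_2)\ge2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
If $\Gamma\notin{\rm G}\cdot\Hopf$, combine \eqref{eq:dichotomy}, \eqref{eq:indices} and Proposition~\ref{prop:Q}. For $\Hopf$ we have $c=0$. Write $f=f_0+f_1$ and $g=g_0+g_1$, where $f_0,g_0$ are constants and $f_1,g_1$ have mean zero. Then
\[
 Q(f,g)=-2\pi^2(f_0-g_0)^2+\pi\int(f_1'^2-f_1^2)+\pi\int(g_1'^2-g_1^2).
\]
By Wirtinger's inequality, $\ind Q=1$. Finally, $\ind_3(\Hopf)=0$ by \cite[Proposition~4.3]{LL}.
\end{proof}

To pass from index to energy we use a universal bound on the potential of $Q_2$.

\begin{lemma}\label{lem:Wirtinger}
Let $\dd t=\rho_1\dd\ell_2$, so that $t$ ranges over a circle of length $E$, and let $h=\rho_1g$. Then
\[
 Q_2(g)=\int\bigl(h_t^2-Kh^2\bigr)\dd t,\qquad K\le\pi^{-2}.
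\]
\end{lemma}

\begin{proof}
Write $\rho=\rho_1$ and $W(y)=2\int_{\gamma_1}|x-y|^{-4}\dd\ell_1$. Then $Q_2(g)=\int(\rho g'^2-Wg^2)\dd\ell_2$. An integration by parts gives the stated form with $K=W/\rho^3-\rho_{tt}/\rho$, that is,
\[
 \rho^2K=\frac W\rho-\frac{\rho''}\rho+\frac{\rho'^2}{\rho^2}.
\]
Fix $y$ and put $T=y'$. The inverted curve $q=(x-y)/|x-y|^2$, $x\in\gamma_1$, is closed. Its length element is $\dd\ell_1/|x-y|^2$, so its length is $\rho$. Let a bar denote the mean with respect to this length element, and put $q_T=q\cdot T$. Differentiation under the integral gives
\[
 W=2\rho\,\overline{|q|^2},\qquad D\rho=2\rho\,\bar q,\qquad
 D^2\rho(T,T)=\rho\bigl(8\,\overline{q_T^2}-2\,\overline{|q|^2}\bigr).
\]
By \eqref{eq:EL}, $y''=2(\bar q-\bar q_TT)$. Hence $\rho'/\rho=2\bar q_T$ and
\[
 \rho''/\rho=8\,\overline{q_T^2}-2\,\overline{|q|^2}+4|\bar q|^2-4\bar q_T^{\,2}.
\]
Therefore
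\[
 \rho^2K=4\,\overline{|q-\bar q|^2}-8\,\overline{(q_T-\bar q_T)^2}.
\]
Wirtinger's inequality for the closed curve $q$ gives $\overline{|q-\bar q|^2}\le(\rho/2\pi)^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
Let $\Gamma\notin{\rm G}\cdot\Hopf$. By \eqref{eq:dichotomy} we may assume $\ind Q_2\ge2$. There is then a function $g$ with $Q_2(g)<0$ and $\int h\dd t=0$. By Lemma~\ref{lem:Wirtinger},
\[
 \Bigl(\frac{2\pi}E\Bigr)^2\int h^2\dd t\le\int h_t^2\dd t<\frac1{\pi^2}\int h^2\dd t .
\]
Thus $E>2\pi^2$.
\end{proof}

\section{Loops of links and their widths}\label{sec:loops}

In this section we find loops of links along which one component must cross itself, and along which the energy must therefore become large.

Let $\sP$ be the set of pairs of Lipschitz maps $\Sph^1\to\Sph^3$ with disjoint images, and let $\sP_k$ be the subset with linking number $k$. We give $\sP$ the topology of \emph{strict convergence}: the curves converge uniformly and their lengths converge. By lower semicontinuity of length on subintervals, the arclength functions then converge uniformly. Hence the length measures converge weakly, the potentials converge smoothly away from the curves, and $E$ is continuous. A \emph{loop} is a continuous map $u\mapsto\Gamma_u=(\gamma_{1,u},\gamma_{2,u})$ from $\Sph^1$ to $\sP_k$.

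Fix $j>|k|$, and identify $\Sph^3$ with the unit quaternions. Given a loop, define
\[
 F:\Sph^1\times\Sph^1\times(0,2\pi)\to\Sph^3,\qquad
 F(u,s,h)=\gamma_{1,u}(s)^{-1}\gamma_{1,u}(s+h).
\]
At a point of $F^{-1}(1)$, the restriction of $\gamma_{1,u}$ to $[s,s+h]$ is a closed curve. Let $\lambda$ be its linking number with $\gamma_{2,u}$. The function $\lambda$ is locally constant on $F^{-1}(1)$. It equals $0$ for $h$ near $0$, and $k$ for $h$ near $2\pi$, uniformly in $(u,s)$. Since $j\ne0,k$, the set $Z_j=\{\lambda=j\}$ is compact and relatively open in $F^{-1}(1)$. Let $\sigma_j\in\Z$ be the degree of $F$ over $1$, on a neighborhood of $Z_j$ whose closure contains no other point of $F^{-1}(1)$.

The set $Z_j$ remains compact and relatively open over a homotopy. So $\sigma_j$ is unchanged by any homotopy of the loop that is continuous in the uniform topology and keeps the two components disjoint. Define the \emph{width}
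\[
 w_{j,k}=\inf\Bigl\{\max_uE(\Gamma_u):\ (\Gamma_u)\text{ is a loop in }\sP_k\text{ with }\sigma_j\ne0\Bigr\}.
\]

\begin{proposition}\label{prop:width}
There is a constant $C$, independent of $j$ and $k$, such that $4\pi(2j-k)\le w_{j,k}\le Cj$.
\end{proposition}

\begin{proof}
If $\sigma_j\ne0$, then $Z_j$ is not empty. Some $\gamma_{1,u}$ is thus a concatenation of two closed curves whose linking numbers with $\gamma_{2,u}$ are $j$ and $k-j$. The energy is additive under concatenation, so \eqref{eq:Gauss} gives the lower bound.

For the upper bound we work in a stereographic chart. Let
\[
 \eta_\eps(s)=(\sin s,\sin2s,\eps\cos s),\qquad-1\le\eps\le1 .
\]
For $\eps\ne0$ this is an unknot, since it projects bijectively onto an ellipse. The curve $\eta_0$ is a figure eight with double point $\eta_0(0)=\eta_0(\pi)$. There the partial derivatives of $\eta_\eps(s')-\eta_\eps(s)$ in $\eps,s,s'$ are linearly independent. Choose an ambient isotopy, supported in a ball, that carries the parametrized unknot $\eta_1$ to $\eta_{-1}$. Choose smooth loops $a$ and $b$ that are based at a point outside this ball, avoid every $\eta_\eps$, and have linking numbers $(1,0)$ and $(0,1)$ with the lobes $\eta_0|_{[0,\pi]}$ and $\eta_0|_{[\pi,2\pi]}$.

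Start from the pair $(\eta_{-1},a^jb^{k-j})\in\sP_k$, and perform three moves.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item Increase $\eps$ from $-1$ to $1$.
\item Apply the isotopy to both components. We arrive at $(\eta_{-1},\tilde a^j\tilde b^{k-j})$, where $\tilde a,\tilde b$ are the images of $a,b$.
\item The group $\pi_1(\Sph^3\setminus\eta_{-1})$ is $\Z$, and each of $a,b,\tilde a,\tilde b$ has linking number $1$ with $\eta_{-1}$. Choose smooth based homotopies from $\tilde a$ to $a$ and from $\tilde b$ to $b$ in this complement, and apply them to all letters of the word.
\end{enumerate}
This closes up to a loop. The first component is embedded except at $\eps=0$, where $F^{-1}(1)$ has two regular points, with $\lambda=j$ and $\lambda=k-j\ne j$. Hence $\sigma_j=\pm1$. The motions of the first component and of each letter do not depend on $j$ or $k$. The word has $2j-k<3j$ letters, so the energy stays below $Cj$.
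\end{proof}

\section{Normalization, curve shortening and compactness}\label{sec:compact}

The M\"obius group is not compact, and the pairs in a loop may be split. We first give a normalization that needs no topological hypothesis.

\begin{lemma}\label{lem:gauge}
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item There is a universal $\iota>0$ such that, for every nonconstant closed Lipschitz curve $\gamma$, the metric $g_\gamma$ is complete and has injectivity radius at least $\iota$.
\item Let $0<\Lambda_0<\Lambda_1$. Every pair with $\Lambda_0\le E\le\Lambda_1$ has a M\"obius image whose two lengths are bounded above and below, and whose components are a definite distance apart. The positive bounds depend only on $\Lambda_0$ and $\Lambda_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Send a given point of $\Sph^3\setminus\gamma$ to the north pole. After a similarity of the stereographic chart, $\gamma$ passes through the origin and has Euclidean length $1$. It then lies in the ball of radius $1/2$, and $1\le L(\gamma)\le2$. On the closed northern hemisphere, $\rho_\gamma$ lies between two universal positive constants and its derivatives of each order are universally bounded. This proves (i).

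For (ii), apply this normalization to $\gamma_2$ and a point of $\gamma_1$. Either $\gamma_1$ leaves the hemisphere, and then $L(\gamma_1)\ge\pi$, or $\Lambda_0\le\int_{\gamma_1}\rho_2\dd\ell_1\le C_0L(\gamma_1)$ with $C_0$ universal. So both lengths are at least some $l>0$. We conclude as in \cite[Proposition~3.1]{LL}. The inequality $E\ge L(\gamma_1)L(\gamma_2)/4$ bounds the lengths above. If $d$ is the distance between the curves, then $E\ge\int_0^l\int_0^l(d+s+t)^{-2}\dd s\dd t$, which bounds $d$ below.
\end{proof}

Similarly, if $L(\gamma)\ge l$ and $z$ is at distance $d(z)$ from $\gamma$, then
\begin{equation}\label{eq:log}
 \rho_\gamma(z)\ge\int_0^l\frac{\dd t}{(d(z)+t)^2}\ge\frac{l}{(2+l)\,d(z)} .
\end{equation}
So $\log d$ is Lipschitz for $g_\gamma$, with a constant depending only on $l$.

Fix a level $w>0$ and an integer $N\ge2$ with $(w+1)/N<\iota$, and put $t_i=\pi i/N$. For a pair with $0<E\le w+1$, keep $\gamma_2$ fixed and change $\gamma_1$ in three stages, using the metric $g_{\gamma_2}$.
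\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\item Reparametrize $\gamma_1$ by constant speed, keeping $\gamma_1(0)$.
\item Replace it on each interval $[t_{2i},t_{2i+2}]$ by the minimizing geodesic with the same endpoints.
\item Do the same on each interval $[t_{2i-1},t_{2i+1}]$.
\end{enumerate}
Each stage is the end of a homotopy. In (a) we interpolate linearly between the two parametrizations. In (b) and (c) we replace a growing initial part of each arc. Running these in succession gives maps $\Psi_1^\theta$, $0\le\theta\le1$, with $\Psi_1^0$ the identity. They do not increase $E$, and they commute with M\"obius transformations. They are continuous in $(\theta,\Gamma)$, because weighted arclength functions vary continuously under strict convergence, and short geodesics depend continuously on their endpoints and on the metric. Define $\Psi_2^\theta$ by exchanging the components.

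Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,w/4]$ and to $1$ on $[w/2,\infty)$. Set
\[
 \Phi_i(\Gamma)=\Psi_i^{\chi(E(\Gamma))}(\Gamma),\qquad \Phi=\Phi_2\circ\Phi_1,
\]
with $\Phi_i(\Gamma)=\Gamma$ when $E(\Gamma)=0$. Thus $\Phi$ is a continuous self-map of $\{E\le w+1\}\subset\sP$. It is homotopic to the identity, and $E\circ\Phi\le E$.

Call a critical pair \emph{geodesically parametrized} if each component has constant speed for the metric of the other. Such pairs are fixed by $\Phi$.

\begin{proposition}\label{prop:PS}
Suppose that $E(\Gamma_n)\to w$ and $E(\Phi\Gamma_n)\to w$. After M\"obius transformations, a subsequence of $\Phi\Gamma_n$ converges in $W^{1,\infty}$ to a geodesically parametrized critical pair of energy $w$.
\end{proposition}

\begin{proof}
Write $\Gamma_n=(\alpha_n,\beta_n)$ and $\Phi\Gamma_n=(\hat\alpha_n,\hat\beta_n)$. The intermediate pair $(\hat\alpha_n,\beta_n)$ also has energy tending to $w$, so for large $n$ all stages are carried out in full. By stage (a), we may assume that $\alpha_n$ has constant speed for $g_{\beta_n}$, and that $\beta_n$ has constant speed for $g_{\hat\alpha_n}$.

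Normalize $(\hat\alpha_n,\beta_n)$ by Lemma~\ref{lem:gauge}(ii). Along a subsequence, the images converge to disjoint compact sets $K_1,K_2$, and the length measures converge weakly to nonzero measures $\nu_1,\nu_2$. The metrics $g_{\hat\alpha_n}$ and $g_{\beta_n}$ converge smoothly, off $K_1$ and $K_2$ respectively, to the metrics $g_{\nu_1}$ and $g_{\nu_2}$ defined by the potentials of these measures. By \eqref{eq:log}, all curves that occur in the construction stay in compact subsets of the relevant domains, and the limit metrics are complete. Their geodesics of length less than $\iota$ are limits of minimizing geodesics, so their injectivity radii are at least $\iota$.

A subsequence of $\alpha_n$ converges uniformly to a curve $\alpha$ with $g_{\nu_2}$-speed at most $w/2\pi$. The polygons produced in (b) and (c) converge, smoothly on each side, to the corresponding polygons of $\alpha$. Each side of either limit polygon has length at most $w/N$. The second polygon has length $w$, and the first is at least as long. So every side has length exactly $w/N$. It follows that $\alpha$ is minimizing on each interval $[t_i,t_{i+2}]$ and coincides with both polygons. Hence $\alpha$ is a closed geodesic of $g_{\nu_2}$ with speed $w/2\pi$, and $\hat\alpha_n\to\alpha$ in $W^{1,\infty}$. In particular, $\nu_1$ is the length measure of $\alpha$.

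In the same way, $\beta_n$ converges uniformly, and $\hat\beta_n$ converges in $W^{1,\infty}$, to a closed geodesic $\beta$ of $g_{\nu_1}=g_\alpha$ with speed $w/2\pi$. The round speed of $\beta_n$ is
\[
 \frac{E(\hat\alpha_n,\beta_n)}{2\pi\,\rho_{\hat\alpha_n}(\beta_n)},
\]
which converges uniformly to that of $\beta$. So $\nu_2$ is the length measure of $\beta$, and $\alpha$ is a geodesic of $g_\beta$. Thus $(\alpha,\beta)$ is critical.
\end{proof}

\begin{remark}\label{rem:split}
Apply Proposition~\ref{prop:PS} to critical pairs with $E\to2\pi^2$. By Corollary~\ref{cor:energy}, every limit lies in ${\rm G}\cdot\Hopf$, so the pairs eventually have linking number $\pm1$. Hence Theorem~\ref{thm:LL} holds without the non-split hypothesis, after decreasing $\eps_0$.
\end{remark}

We also need a normalization that depends continuously on the pair. If $E(\Gamma)>0$, the probability measure $m=E^{-1}\rho_2\dd\ell_1$ on $\Sph^3$ has no atoms and transforms naturally under M\"obius maps. It has a unique conformal barycenter, that is, a point $b(\Gamma)$ of the open unit ball with $\int T_{b(\Gamma)}\dd m=0$, and this point depends continuously on $m$ \cite{DE,Her}. Call $\Gamma$ \emph{centered} if $b(\Gamma)=0$. Define
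\[
 \mathcal C(\Gamma)=T_{\chi(E(\Gamma))\,b(\Gamma)}\,\Gamma,
\]
with $\mathcal C(\Gamma)=\Gamma$ when $E(\Gamma)=0$. This map preserves $E$ and is homotopic to the identity. It centers every pair with $E\ge w/2$. Two centered M\"obius images of the same pair differ by a rotation. Consequently, in Proposition~\ref{prop:PS} a subsequence of $\mathcal C\Phi\Gamma_n$ converges in $W^{1,\infty}$ to a centered critical pair.

\section{Proof of the multiplicity theorem}\label{sec:proof}

We first show that the sublevel set is locally connected near a critical pair of index at least two. We then use this to push a nearly optimal loop below its width. Let $B(\Gamma,r)\subset\sP$ denote the ball for the $W^{1,\infty}$ norm, chosen to dominate the uniform norm. Paths that are continuous for this norm are strictly continuous.

\begin{lemma}\label{lem:local}
Let $\Gamma_*$ be a smooth critical pair with energy $w$ and $\ind_3(\Gamma_*)\ge2$, and let $\delta>0$. Then $\Gamma_*$ is a limit of pairs with $E<w$. Moreover, there is $r\in(0,\delta)$ such that any two pairs in $B(\Gamma_*,r)\cap\{E<w\}$ are joined by a path in $B(\Gamma_*,\delta)\cap\{E<w\}$.
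\end{lemma}

\begin{proof}
Choose smooth fields $\xi_1,\xi_2$ that span a plane on which $\delta^2E$ is negative definite. For small $a\in\R^2$, let $P_a\Gamma$ be the radial projection of $\Gamma+a_1\xi_1+a_2\xi_2$ to $\Sph^3$. Near $\Gamma_*$ the speeds are bounded away from zero. So $a\mapsto E(P_a\Gamma)$ is $C^2$, and its derivatives depend continuously on $\Gamma\in W^{1,\infty}$. For $\Gamma=\Gamma_*$ it has a nondegenerate maximum at $a=0$, which gives the first assertion.

We can therefore find $\tau,r'>0$ such that, for every $\Gamma\in B(\Gamma_*,r')$:
\begin{itemize}
\item $P_a\Gamma\in B(\Gamma_*,\delta)$ for $|a|\le\tau$;
\item $a\mapsto E(P_a\Gamma)$ is concave on the disc $|a|\le\tau$;
\item $E(P_a\Gamma)<w$ for $|a|=\tau$.
\end{itemize}
For small $r$, any $\Gamma^0,\Gamma^1\in B(\Gamma_*,r)$ are joined in $B(\Gamma_*,r')$ by the radial projection $\Gamma^v$, $0\le v\le1$, of the segment between them. Suppose $E(\Gamma^0),E(\Gamma^1)<w$. A concave function on the disc is nonincreasing along at least one of two opposite radii. So each $\Gamma^i$ is joined in $\{E<w\}$ to some $P_{a^i}\Gamma^i$ with $|a^i|=\tau$. Join these two pairs by $P_{a(v)}\Gamma^v$, where $a(v)$ runs along the circle $|a|=\tau$.
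\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $w=w_{j,k}$, and let $\cK$ be the set of centered, geodesically parametrized critical pairs with energy $w$ and linking number $k$. By Proposition~\ref{prop:width}, it suffices to find an element of $\cK$ with $\ind_3\le1$.

By Proposition~\ref{prop:PS} and the end of Section~\ref{sec:compact}, $\cK$ is compact in $W^{1,\infty}$. Moreover, for each $\eta>0$ there is $\eps\in(0,1)$ such that $\mathcal C\Phi\Gamma$ is within $\eta$ of $\cK$ whenever $\Gamma\in\sP_k$, $E(\Gamma)\le w+\eps$ and $E(\Phi\Gamma)\ge w-\eps$. Take a loop with $\sigma_j\ne0$ and energy at most $w+\eps$, and apply $\mathcal C\Phi$ to it. We obtain a loop $(\Gamma_u)$ with $\sigma_j\ne0$ such that
\begin{equation}\label{eq:tight}
 E(\Gamma_u)\ge w-\eps\quad\Longrightarrow\quad
 \Gamma_u\in B(\Gamma_*,\eta)\ \text{ for some }\Gamma_*\in\cK .
\end{equation}
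Since $\max_uE(\Gamma_u)\ge w$, the set $\cK$ is not empty.

Suppose that $\ind_3\ge2$ on all of $\cK$. Let $d>0$ be the least distance between the two components of an element of $\cK$, and put $\delta=d/20$. By Lemma~\ref{lem:local} and compactness, there is $r\in(0,\delta)$ with the following property: for every $\Gamma_*\in\cK$, any two pairs in $B(\Gamma_*,r)\cap\{E<w\}$ are joined in $B(\Gamma_*,2\delta)\cap\{E<w\}$. Again by compactness, there is $\eta\in(0,r/4)$ such that elements of $\cK$ at uniform distance at most $3\eta$ are at $W^{1,\infty}$ distance less than $r/2$. Take $\eps$ and $(\Gamma_u)$ as in \eqref{eq:tight} for this $\eta$.

Divide the circle into intervals $[u_m,u_{m+1}]$ on which $\Gamma_u$ oscillates by less than $\eta$ in the uniform norm, and $E(\Gamma_u)$ oscillates by less than $\eps$. Call an interval \emph{high} if $E\ge w$ somewhere on it. For each endpoint $u_m$ of a high interval, \eqref{eq:tight} gives $\Gamma_m^*\in\cK$ with $\Gamma_{u_m}\in B(\Gamma_m^*,\eta)$. If $E(\Gamma_{u_m})<w$, put $\tilde\Gamma_m=\Gamma_{u_m}$. Otherwise both adjacent intervals are high, and we let $\tilde\Gamma_m$ be any pair in $B(\Gamma_m^*,\eta)$ with $E<w$.

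On a high interval, $\Gamma_m^*$ and $\Gamma_{m+1}^*$ are at uniform distance at most $3\eta$. Hence $\tilde\Gamma_m$ and $\tilde\Gamma_{m+1}$ both lie in $B(\Gamma_m^*,r)$. Replace the loop on this interval by a path joining them in $B(\Gamma_m^*,2\delta)\cap\{E<w\}$, and leave the other intervals unchanged. The new loop has $\max E<w$.

On each high interval, both loops are within uniform distance $2\delta$ of $\Gamma_m^*$. As $4\delta<d$, moving corresponding points along short great-circle arcs gives a homotopy between the loops that keeps the components disjoint. So the new loop has $\sigma_j\ne0$. This contradicts the definition of $w$, and the theorem is proved.
\end{proof}

\end{document}
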